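\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
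\numberwithin{equation}{section}

\title{Local Equilibrium and a Liouville Theorem\\ for Stochastic Porous Media Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider non-negative solutions of stochastic porous media equations on $\RR^d$, $d\geq3$, with multiplicative noise of arbitrary strength, including the branching coefficient $\sqrt u$. Every solution is shown to approach a one-parameter family of stationary solutions, in time average and uniformly in the initial condition. This yields a Liouville theorem: every invariant measure is a mixture of the laws of this family. No moments, growth conditions or translation invariance are assumed. For constant initial data the convergence has a polynomial rate.
\end{abstract}

\tableofcontents

\section{Introduction}

This article describes the long time behaviour of all non-negative solutions of
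\begin{equation}\label{eq:spm}
 \mathrm{d}u=\Delta u^m\dd t+\sigma(u)\dd W\qquad\text{on }\RR^d,
\end{equation}
where $d\geq3$, $m>1$, the noise is white in time with a smooth, non-negative spatial covariance of finite range, and $\sigma$ is non-decreasing with $\sigma(0)=0$ (see Section \ref{s:form}). The main examples are $\sigma(u)=\lambda u^\gamma$ with $\gamma\in[\frac12,1]$ and any $\lambda>0$. To each density $\theta\geq0$ we associate a stationary solution $v_\theta$ with mean $\theta$. The main theorem says that this family attracts every solution (see Theorem \ref{thm:main}): for each $r\geq1$,
\begin{equation}\label{eq:main}
 \lim_{T\to\infty}\ \sup_u\ \frac1T\int_0^T\EE\inf_{\theta\in\QQ_+}\int_t^{t+r}\!\!\int_{B_r}\big|e^{-u(s,x)}-e^{-v_\theta(s,x)}\big|\dd x\dd s\dd t=0 .
\end{equation}
The supremum runs over all non-negative solutions on $[0,\infty)$, with no condition at spatial infinity. The exponential is there because a solution may tend to $+\infty$. We also obtain a Liouville theorem (see Theorem \ref{thm:liouville}): every stationary solution equals $v_\Theta$ for a random density $\Theta$ independent of the noise. Thus the invariant measures are exactly
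\[
 \int_{[0,\infty)}\mu_\theta\,\pi(\mathrm{d}\theta),\qquad \mu_\theta:=\mathrm{Law}(v_\theta(0)),
\]
with $\pi$ a probability measure. In particular, they are all translation invariant.

Our starting point is the work of Dareiotis, Gess and Tsatsoulis \cite{DGT}, which was motivated by interacting branching particles. On a bounded domain with Dirichlet data, they showed that any two solutions merge at rate $t^{-1/(m-1)}$, uniformly in the initial conditions. Their proof uses an $L^1$-norm whose weight solves $\Delta w=-1$, and so measures the loss of mass through the boundary. On $\RR^d$ there is no such positive weight, and solutions with different densities do not merge.

We use a different source of dissipation. Let $u,v$ be solutions, and let $y^\pm$, $f^\pm$, $g^\pm$ be the positive and negative parts of $u-v$, $u^m-v^m$, $\sigma(u)-\sigma(v)$. Then
\[
 \mathrm{d}y^\pm=\Delta f^\pm\dd t+g^\pm\dd W-\mathrm{d}\nu ,
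\]
where the measure $\nu\geq0$ records the mutual annihilation of $y^+$ and $y^-$. One has to show that the two signs cannot coexist without annihilating, although the diffusion is degenerate and the noise may be strong. Let $G_B$ be the Green operator of a ball $B$, and $H_B$ the harmonic extension from $\partial B$. Informally, up to a martingale,
\begin{equation}\label{eq:idea}
 \mathrm{d}\la y^+,G_By^-\ra\geq\big(\la H_Bf^+,y^-\ra+\la H_Bf^-,y^+\ra\big)\dd t-\la G_B(y^++y^-),\mathrm{d}\nu\ra .
\end{equation}
The singularity of $G_B$ does not contribute because $f^\pm y^\mp=0$. The It\^o correction, which obstructs the usual $H^{-1}$-method, has a favourable sign because $g^\pm\geq0$. So $\nu$ controls the coexistence of the two signs on every scale. Comparing $u$ with each $v_\theta$ then shows that $u$ is close to equilibrium in measure on some large scale. A local maximum principle, which requires no bounds on $u$, transfers this information to a fixed ball.

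\subsection{Comments on the literature}

For ergodicity of stochastic porous media equations on bounded domains we refer to \cite{DGT} and its references. The underlying $L^1$-theory is due to Dareiotis, Gerencs\'er and Gess \cite{DGG}. Square root coefficients were treated by Fehrman and Gess \cite{FG}, from whom we borrow the idea of truncating near $u=0$.

The model for our Liouville theorem is the work of Bramson, Cox and Greven on critical branching Brownian motion and the Dawson--Watanabe process. They proved that for $d\geq3$ every invariant measure is a mixture of a one-parameter family \cite{BCG97}, and that for $d\leq2$ the only one is $\delta_0$ \cite{BCG93}. In those processes different families evolve independently. Non-linear diffusion destroys this property.

For the stochastic heat equation, that is $m=1$, stationary solutions on $\RR^d$ were constructed for weak noise by Gu and Li \cite{GL} and by Chen and Eisenberg \cite{CE}, among others. Still for weak noise, Joseph, Khoshnevisan, Kim and Mueller \cite{JKKM} classified the annealed ergodic invariant measures, and H.~Chen \cite{Ch} identified a class of stationary solutions with bounded harmonic functions. We know of no earlier result for a non-linear diffusion with noise that classifies all invariant measures on $\RR^d$, or that is uniform over all solutions as \eqref{eq:main} is.

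Several of our tools have classical antecedents. Comparing with a family of equilibria until discrepancies of opposite sign disappear is Liggett's coupling method \cite{Li}. Inequality \eqref{eq:idea} is in the spirit of Glimm's interaction functional \cite{Gl} and of compensated compactness \cite{Ta}. The moment bounds combine partial balayage \cite{GS} with a De Giorgi type iteration. Lemma \ref{lem:fkg} is a correlation inequality of the kind studied in \cite{HP}. Lemmata \ref{lem:spread} and \ref{lem:local} play the role of the deterministic estimates of Aronson and Caffarelli \cite{AC} and Dahlberg and Kenig \cite{DK}.

\subsection{Organisation of the article}

Section \ref{s:form} contains the definitions and Section \ref{s:results} the results. The $L^1$-estimates, including a rigorous form of \eqref{eq:idea}, are in Section \ref{s:L1}. We construct $v_\theta$ in Section \ref{s:construction} and treat arbitrary solutions in Section \ref{s:ergodicity}. The appendices contain the proofs of Kato's inequality and of existence.

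\subsection{Notation}

We write $B_r(x)$ for a ball, $B_r=B_r(0)$, $\fint$ for an average, and $\la\cdot,\cdot\ra$ for the pairing in $x$. The set of non-negative rationals is $\QQ_+$. The kernels of $(-\Delta)^{-1}$ and $(\lambda-\Delta)^{-1}$ are $G(x)=c_d|x|^{2-d}$ and $G_\lambda\leq G$. We fix a smooth $\zeta:\RR^d\to[0,1]$, compactly supported in $B_1$ and equal to $1$ on $B_{1/2}$, and a smooth even probability density $\rho$ supported in $B_1$. We set
\[
 \zeta_R=\zeta(\cdot/R),\qquad \rho_R=R^{-d}\rho(\cdot/R),\qquad \phi_{a,R}=G*\Big(\frac{\one_{B_a}}{|B_a|}-\frac{\one_{B_R}}{|B_R|}\Big)\quad(a\leq R).
\]
By Newton's theorem, $\phi_{a,R}\in C^{1,1}$ and
\begin{equation}\label{eq:newton}
 0\leq\phi_{a,R}\leq C(a\vee|x|)^{2-d}\one_{B_R},\qquad \phi_{a,R}\geq c\,(a\vee|x|)^{2-d}\ \text{ on }B_{R/2}\text{ if }a\leq R/2 .
\end{equation}
Constants $c,C>0$ may depend on the data in Assumption \ref{as} and on the densities, exponents and moment bounds fixed in the statement at hand. Unless indicated, they do not depend on the scales $\ell,R,T$.

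\section{Formulation}\label{s:form}

Let $Z$ be a two-sided cylindrical Wiener process on $L^2(\RR^d)$ with respect to a filtration $(\cF_t)_{t\in\RR}$ satisfying the usual conditions. The filtration may be larger than the one generated by $Z$.

\begin{assumption}\label{as}
We have $d\geq3$ and $m>1$.
\begin{enumerate}
\item[a.] $W=\kappa*Z$, where $\kappa\in C_c^\infty(\RR^d)$ is even and non-negative.
\item[b.] The function $\sigma:[0,\infty)\to[0,\infty)$ is non-decreasing, $\sigma(0)=0$, and for some $K$ and all $a,b\geq0$,
\[
 |\sigma(a)-\sigma(b)|\leq K\big(|a-b|^{1/2}+|a-b|\big).
\]
\end{enumerate}
\end{assumption}

This assumption is in force throughout. The spatial covariance of $W$ is $\Gamma=\kappa*\kappa\geq0$. Since $C_0:=\int G\Gamma<\infty$, the It\^o correction in $H^{-1}$ satisfies
\begin{equation}\label{eq:HS}
 \iint (G\Gamma)(x-x')g(x)g(x')\dd x\dd x'\leq C_0\|g\|_{L^2}^2 .
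\end{equation}

\begin{definition}\label{def:sol}
A \emph{solution} on an interval $I$ is a progressively measurable process $u\geq0$ with values in $L^1_{\rm loc}(\RR^d)$ such that $u^m\in L^2_{\rm loc}(I;H^1_{\rm loc})$ almost surely and, for each $\phi\in C_c^\infty(\RR^d)$, almost surely for all $s\leq t$ in $I$,
\[
 \la u(t)-u(s),\phi\ra=\int_s^t\la u^m,\Delta\phi\ra\dd t'+\int_s^t\la\sigma(u)\phi,\mathrm{d}W\ra .
\]
A process $u\geq0$ is \emph{tame} if $\sup_{t\in J,\,x}\EE\int_{B_1(x)}u(t)^p<\infty$ for all $p\geq1$ and all compact $J\subset I$.
\end{definition}

\begin{definition}
A solution on $\RR$ is \emph{stationary} if the law of $(u(t+\cdot),Z(t+\cdot)-Z(t))$ does not depend on $t$. An \emph{invariant measure} is the law of $u(0)$ for a stationary solution $u$.
\end{definition}

This definition does not require a choice of state space. If a solution map for \eqref{eq:spm} generates a Markov semigroup on some space, then by Kolmogorov's extension theorem each invariant measure of the semigroup is invariant in our sense.

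Random fields are \emph{homogeneous} if their joint law with $Z$ is invariant under spatial translations. For such fields we omit the variable $x$ in expectations.

\section{Main results}\label{s:results}

\subsection{Well-posedness}

We only need to construct solutions for bounded data.

\begin{proposition}\label{prop:wp}
Let $\xi\geq0$ be $\cF_s$-measurable and bounded by a constant. There is a unique tame solution $u=u_s(\cdot;\xi)$ on $[s,\infty)$ with $u(s)=\xi$. It is a measurable function of $(\xi,Z)$, commutes with translations, and lies below every solution $v$ with $v(s)\geq\xi$. For every $T$ we have $\sup_x\EE\int_s^T\!\int_{B_1(x)}|\nabla u^m|^2<\infty$. If $\xi$ is supported in a fixed ball, then for all $p\geq1$
\[
 \sup_{t\in[s,T]}\EE\int_{\RR^d}u(t)^p+\EE\int_s^T\!\!\int_{\RR^d}|\nabla u^m|^2<\infty .
\]
\end{proposition}

\subsection{Ergodicity}

The first theorem provides the stationary solutions and a rate of convergence to them.

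\begin{theorem}\label{thm:family}
Let $\alpha=\frac{d-2}{2(d-1)(m+1)}$. For every $\theta\geq0$ there is a homogeneous stationary solution $v_\theta$ such that
\[
 \EE|u_s(t;\theta)-v_\theta(t)|\leq C_\theta(t-s)^{-\alpha},\qquad s<t .
\]
It is a function of $Z$ that commutes with translations in space and time. It has mean $\theta$ and finite moments of all orders. Moreover $v_0=0$, $v_\theta\leq v_{\theta'}$ for $\theta\leq\theta'$, and $\EE|v_\theta/\theta-1|\to0$ as $\theta\to\infty$.
\end{theorem}

Being functions of white noise, the $v_\theta$ are ergodic in space and in time. The next two theorems are our main results. The solutions in them need not be tame or homogeneous.

\begin{theorem}\label{thm:main}
For every $r\geq1$ the limit \eqref{eq:main} holds. The supremum is over all solutions on $[0,\infty)$, on all stochastic bases.
\end{theorem}

\begin{theorem}\label{thm:liouville}
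Let $u$ be a stationary solution. There is a random variable $\Theta\in[0,\infty)$, independent of $Z$, such that almost surely $u=v_\Theta$ almost everywhere in $\RR\times\RR^d$. The invariant measures of \eqref{eq:spm} are exactly the mixtures of the measures $\mu_\theta=\mathrm{Law}(v_\theta(0))$.
\end{theorem}

Here $v_\Theta:=\sup\{v_\theta:\theta\in\QQ_+,\ \theta\leq\Theta\}$. In Theorem \ref{thm:main} the density may depend on time, since the initial condition may have different densities on different scales. If it has a single density, that density is selected.

\begin{corollary}\label{cor:density}
Let $\xi\geq0$ be deterministic and bounded, with $\xi(R\,\cdot)\to\theta$ in the sense of distributions as $R\to\infty$. Then for every $r$
\[
 \lim_{T\to\infty}\fint_0^T\EE\int_{B_r}|u_0(t;\xi)-v_\theta(t)|\dd x\dd t=0 .
\]
\end{corollary}

\begin{remark}
We do not claim that $\alpha$ is optimal, and we do not remove the time average in Theorem \ref{thm:main}. Dimensions $d\leq2$ are not treated. In view of \cite{BCG93}, one does not expect non-zero stationary solutions there when the noise is non-trivial.
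\end{remark}

\section{The defect measure and $L^1$-estimates}\label{s:L1}

We say that a triple of processes $(y,f,g)$ has \emph{defect} $\nu$ if $\nu$ is an adapted random Radon measure, without atoms in time, such that
\begin{equation}\label{eq:defect}
 \mathrm{d}\la y,\phi\ra=\la f,\Delta\phi\ra\dd t+\la g\phi,\mathrm{d}W\ra-\int\phi(x)\,\nu(\mathrm{d}t,\mathrm{d}x)
\end{equation}
for all $\phi\in C_c^\infty$. By approximation, \eqref{eq:defect} extends to compactly supported $\phi\in C^{1,1}$. The following form of Kato's inequality is proved in Appendix \ref{ap:kato}.

\begin{lemma}\label{lem:kato}
For any two solutions $u,v$, the triple
\[
 (y,f,g)=\big((u-v)^+,\,(u^m-v^m)^+,\,(\sigma(u)-\sigma(v))^+\big)
\]
has a non-negative defect. This remains true if the equation for $v$ has an additional locally integrable drift $b\geq0$ that vanishes on $\{v=0\}$.
\end{lemma}

We call this the triple of $(u-v)^+$. It satisfies $y^m\leq f\leq mu^{m-1}y$. The next lemma shows that smallness on a large ball persists.

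\begin{lemma}\label{lem:prop}
Let $(y,f,g)$ be non-negative with defect $\nu-\nu'$, where $\nu,\nu'\geq0$. Assume that $y\leq V$, $f\leq mV^{m-1}y$ and $g\leq\sigma(V)$ for a tame process $V$. Then for $p\geq2$, $R\geq1$ and $A\in\cF_0$,
\[
 \EE\one_A\fint_{B_{R/2}}y(t)\leq C\Big(\EE\one_A\fint_{B_R}y(0)+R^{-d}\,\EE\nu'([0,t]\times B_R)+(t/R^2)^p\Big),
\]
where $C$ depends on $p$ and on the moment bounds of $V$ on $[0,t]$.
\end{lemma}

\begin{proof}
Let $Y(s)=R^{-d}\,\EE\one_A\la y(s),\zeta_R^{2p}\ra$. Since $|\Delta\zeta_R^{2p}|\leq CR^{-2}\zeta_R^{2p-2}$, H\"older's inequality gives
\[
 R^{-d}\,\EE\one_A\la f,\Delta\zeta_R^{2p}\ra\leq CR^{-2}Y^{1-1/p}\Big(\EE\fint_{B_R}V^{(m-1)p+1}\Big)^{1/p}.
\]
Hence $Y(s)\leq a+CR^{-2}\int_0^sY^{1-1/p}$ for $s\leq t$, where $a=Y(0)+R^{-d}\EE\nu'([0,t]\times B_R)$. Integrating this inequality gives $Y(t)^{1/p}\leq a^{1/p}+Ct/R^2$.
\end{proof}

Take $p>d/2$, multiply by $R^d$ and let $R\to\infty$. With Lemma \ref{lem:kato} this gives a comparison principle, in which $v$ may have a drift $b$ as in that lemma:
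\begin{equation}\label{eq:comparison}
 u\text{ tame and }u(0)\leq v(0)\quad\Longrightarrow\quad u\leq v .
\end{equation}

We now make \eqref{eq:idea} precise.

\begin{lemma}\label{lem:interaction}
Let $v_1,v_2$ be jointly homogeneous tame solutions on $[0,T]$ with
\begin{equation}\label{eq:moments}
 \fint_0^T\EE(v_1+v_2)^p\dd t\leq C_p\qquad\text{for all }p\geq1 .
\end{equation}
Set $V=v_1+v_2$, $F=v_1^m+v_2^m$ and $S=\sigma(v_1)+\sigma(v_2)$. Let $(y^\pm,f^\pm,g^\pm)$ be non-negative triples, bounded above by $(V,F,S)$, with $f^+y^-=f^-y^+=0$. Assume that the triple with sign $-$ has defect $\nu$ and the triple with sign $+$ has defect $\nu-\nu'$, where $\nu,\nu'\geq0$. Then for $1\leq\ell\leq\sqrt T/2$,
\[
 \fint_0^T\EE\Big[\fint_{B_\ell}f^+\fint_{B_\ell}y^-+\fint_{B_\ell}f^-\fint_{B_\ell}y^+\Big]\dd t\leq\frac{C\ell}{\sqrt T}\Big(1+\ell^{-d}\,\EE\nu([0,T]\times B_{10\ell})\Big)^{1/2}.
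\]
\end{lemma}

\begin{proof}
\emph{Step 1: The kernel.} Let $G_B$ be the Dirichlet Green function of a ball $B$, extended by zero, and set
\[
 \cK(x,x')=\ell^{-d}\int_{B_{5\ell}}G_{B_{4\ell}(z)}(x,x')\dd z .
\]
This kernel is symmetric, non-negative and bounded by $CG(x-x')$. It vanishes unless $x,x'\in B_{9\ell}$ and $|x-x'|\leq8\ell$. By Poisson's formula, $\Delta_x\cK=\Pi(x,x')-a(x')\delta_{x'}$, where $0\leq a\leq C\one_{B_{9\ell}}$ and
\[
 \Pi(x,x')=c\,\ell^{-d-1}\int_{\partial B_{4\ell}(x)}\one_{B_{5\ell}}(z)\frac{(16\ell^2-|x'-z|^2)^+}{|x-x'|^d}\,\mathcal H^{d-1}(\mathrm{d}z)\geq0 .
\]
Let $x,x'\in B_\ell$, so that the indicator equals $1$. If the angle between $z-x$ and $x'-x$ is at most $\pi/3$, then
\[
 16\ell^2-|x'-z|^2=2(z-x)\cdot(x'-x)-|x'-x|^2\geq2\ell|x'-x| .
\]
Therefore $\Pi\geq c\,\ell^{-1}|x-x'|^{1-d}\geq c\,\ell^{-d}$ on $B_\ell\times B_\ell$.

\emph{Step 2: The interaction functional.} A subscript $\eps\in(0,1)$ denotes convolution with $\rho_\eps$. Let $k=\ell^{-2}G_{\ell^{-2}}$, which is a probability density, and let $P=k*V_\eps$. Since $\cK(x,x')\leq C\ell^2k(x-x')$, we have $\int\cK(\cdot,x')y^\pm_\eps(x')\dd x'\leq C\ell^2P$. Apply It\^o's formula to
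\[
 J=\iint\cK(x,x')y^+_\eps(x)y^-_\eps(x')\dd x\dd x' .
\]
The covariation of $y^+_\eps(x)$ and $y^-_\eps(x')$ is non-decreasing, because $g^\pm,\Gamma\geq0$. The contribution of $\nu'$ is also non-negative. We drop both. Let $\chi(t)=\min\{1,t/\ell^2,(T-t)/\ell^2\}$, and let $X_\eps$ be the square bracket in the statement, formed with the mollified fields. Multiplying by $\chi$ and taking expectations gives
\begin{equation}\label{eq:J}
\begin{split}
 c\,\ell^d\int_0^T\chi\,\EE X_\eps\leq{}&\int_0^T|\chi'|\,\EE J+C\,\EE\int_0^T\!\!\int_{B_{9\ell}}(f^+_\eps y^-_\eps+f^-_\eps y^+_\eps)\\
 &+C\ell^2\,\EE\int_{[0,T]\times B_{9\ell}}\chi P\dd\nu_\eps .
\end{split}
\end{equation}
By \eqref{eq:moments}, $\fint_0^T\EE X_\eps^2\leq C$ and $\fint_0^T\EE J^2\leq C\ell^{2d+4}$. The set $\{\chi<1\}$ has length $2\ell^2$, so the Cauchy--Schwarz inequality gives
\[
 \ell^d\int_0^T(1-\chi)\,\EE X_\eps+\int_0^T|\chi'|\,\EE J\leq C\ell^{d+1}\sqrt T .
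\]
The second term on the right of \eqref{eq:J} tends to $0$ with $\eps$, since $f^\pm y^\mp=0$. We apply the Cauchy--Schwarz inequality to the last term. The lemma then follows once we show, with $\psi=\zeta_{18\ell}$ and uniformly in $\eps$, that
\begin{equation}\label{eq:weighted}
 \EE\int\chi\psi P^2\dd\nu_\eps\leq CT\ell^{d-2}.
\end{equation}

\emph{Step 3: Proof of \eqref{eq:weighted}.} By It\^o's formula, up to a martingale,
\[
 \int\psi P^2\dd\nu_\eps=-\mathrm{d}\!\int\psi y^-_\eps P^2+\int\Big(f^-_\eps\Delta(\psi P^2)\dd t+\psi y^-_\eps\big(2P\dd P+\mathrm{d}[P]\big)+2\psi P\dd[y^-_\eps,P]\Big),
\]
where the integrals are in $x$. Since $\ell^2\Delta k=k-\delta_0$,
\[
 \ell^2\Delta P=P-V_\eps,\qquad \mathrm{d}P=\ell^{-2}(k*F_\eps-F_\eps)\dd t+k*(S\dd W)_\eps .
\]
Moreover $\|\nabla k\|_{L^1}=C/\ell$ and $\|k*\Gamma\|_{L^\infty}\leq\ell^{-2}\|G*\Gamma\|_{L^\infty}\leq C\ell^{-2}$. By the last bound, the time derivatives of $[P]$ and $[y^-_\eps,P]$ are bounded by integrals of $S(x')S(x'')$ against deterministic measures of mass at most $C\ell^{-2}$. By Minkowski's inequality and \eqref{eq:moments}, at every $x$ the quantities
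\[
 P,\quad\ell\nabla P,\quad\ell^2\Delta P,\quad k*F_\eps-F_\eps,\quad\ell^2\tfrac{\mathrm{d}}{\mathrm{d}t}[P],\quad\ell^2\tfrac{\mathrm{d}}{\mathrm{d}t}[y^-_\eps,P],\quad y^-_\eps,\quad f^-_\eps
\]
are therefore bounded in every $L^p(\PP\otimes T^{-1}\mathrm{d}t)$. Multiply the identity by $\chi$, integrate in time and take expectations. As $|\chi'|\leq\ell^{-2}$, every term on the right is at most $CT\ell^{d-2}$.
\end{proof}

\section{Construction of the stationary solutions}\label{s:construction}

\subsection{Moments and correlations}

In this subsection $u=u_0(\cdot;\theta)$. This solution is homogeneous, so $\EE u(t)=\theta$.

\begin{lemma}\label{lem:moments}
For all $p\geq1$ and $T>0$ we have $\fint_0^T\EE u^p\dd t\leq C_{p,\theta}$. There are $k_0$ and $C$, independent of $\theta$, such that $\fint_0^T\EE((u-\theta)^+)^2\dd t\leq C\theta^{3-m}$ when $\theta\geq k_0$.
\end{lemma}

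\begin{proof}
\emph{Step 1: An obstacle problem.} Fix $k\geq\theta\vee1$ and $B=B_n$. Let $\|\cdot\|_*$ be the norm of $H^{-1}(B)$ dual to $\|\nabla\cdot\|_{L^2}$, and define
\[
 \Phi(a)=\tfrac12\inf\{\|a-w\|_*^2:w\leq k\}.
\]
For $a\in L^2(B)$ let $\varphi$ minimise $\frac12\int|\nabla\varphi|^2-\int(a-k)\varphi$ over $0\leq\varphi\in H^1_0(B)$. By the regularity theory of the obstacle problem \cite{BS}, $\varphi\in H^2(B)$, $-\Delta\varphi=(a-k)\one_{\{\varphi>0\}}$, and $a\leq k$ on $\{\varphi=0\}$. With $D=\{\varphi>0\}\cup\{a\geq k\}$ we thus have $-\Delta\varphi=(a-k)\one_D$.

The function $w=a+\Delta\varphi$ equals $k$ on $D$ and equals $a<k$ elsewhere. It attains the infimum, because $\la\varphi,w'-w\ra\leq0$ for all $w'\leq k$. So $\Phi(a)=\frac12\|\nabla\varphi\|_{L^2}^2$. Also $\int\Delta\varphi\leq0$, since $\varphi\geq0$ vanishes on $\partial B$. This means $k|D|\leq\int_Da$. Subtracting $k|D|/2$ and using the Cauchy--Schwarz inequality gives the second of the following bounds, valid for $a\geq0$:
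\begin{equation}\label{eq:D}
 k|D|\leq\int_Ba,\qquad k^2|D|\leq4\int_B((a-k/2)^+)^2 .
\end{equation}
For $h\in L^2$ and $e\in H^{-1}$, use the competitor that equals $k$ on $D$ and $(a+h)\wedge k$ on $D^c$. Since $\varphi=0$ on $D^c$,
\begin{equation}\label{eq:taylor}
 \Phi(a+h+e)\leq\Phi(a)+\la\varphi,h+e\ra+\tfrac12\big\|h\one_D+(a+h-k)^+\one_{D^c}+e\big\|_*^2 .
\end{equation}

\emph{Step 2: Evolution of $\Phi$.} From now on $\varphi$ and $D$ correspond to $a=u(t)$. The function $\Phi$ is half the squared distance to a convex set, so its gradient is Lipschitz. Hence $t\mapsto\EE\Phi(u(t))$ is absolutely continuous. Apply \eqref{eq:taylor} with
\[
 h=\sigma(a)(W(t+\delta)-W(t)),\qquad e=u(t+\delta)-a-h .
\]
For almost every $t$, Lebesgue's differentiation theorem and \eqref{eq:HS} give $\EE\|e\|_*^2=o(\delta)$. By dominated convergence,
\[
 \EE\|(a+h-k)^+\one_{D^c}\|_{L^2}^2\leq\EE\int_Bh^2\one_{\{h>k-a>0\}}=o(\delta).
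\]
Since $G_B\leq G$, we also have $\EE\|h\one_D\|_*^2\leq C_0\delta\,\EE\int_D\sigma(a)^2$. Thus
\[
 \frac{\mathrm{d}}{\mathrm{d}t}\EE\Phi(u)\leq-\EE\int_B\nabla u^m\cdot\nabla\varphi+\frac{C_0}2\,\EE\int_D\sigma(u)^2 .
\]
Let $\psi\in C^\infty_c(B)$ equal $1$ on $B_{n-1}$, with $0\leq\psi\leq1$ and $|\nabla\psi|\leq2$. Then
\[
 \int_B\nabla u^m\cdot\nabla\varphi=\int_D\psi\,(u^m-k^m)(u-k)+\int_B\nabla\big((1-\psi)(u^m-k^m)\big)\cdot\nabla\varphi .
\]
For $t\leq T$, the equation and \eqref{eq:HS} give $\EE\|\nabla\varphi\|_{L^2}^2\leq\EE\|u(t)-\theta\|_*^2\leq C_Tn^d$. The layer $B_n\setminus B_{n-1}$ has volume $O(n^{d-1})$. So, after integration in $(\omega,t)$, all terms containing $1-\psi$ are $O(n^{d-1/2})$ as $n\to\infty$. Since $\Phi(u(0))=0$, we obtain
\[
 \EE\int_0^T\!\!\int_D(u^m-k^m)(u-k)\leq\frac{C_0}2\,\EE\int_0^T\!\!\int_D\sigma(u)^2+o(n^d).
\]

\emph{Step 3: Iteration.} We have $(u^m-k^m)(u-k)\geq k^{m-1}(u-k)^2$ and $\sigma(u)^2\leq C(k^2+(u-k)^2)$. As $m>1$, there is $k_0$ such that for $k\geq k_0\vee\theta$
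\[
 \EE\int_0^T\!\!\int_B((u-k)^+)^2\leq Ck^{3-m}\,\EE\int_0^T|D|\dd t+o(n^d).
\]
Let $I(k)=\fint_0^T\EE((u-k)^+)^2\dd t$. Insert \eqref{eq:D}, divide by $T|B|$ and let $n\to\infty$. This gives
\[
 I(k)\leq C\theta k^{2-m},\qquad I(k)\leq Ck^{1-m}I(k/2).
\]
The first bound with $k=\theta$ is the second claim. Iterating the second bound shows that $I(k)$ decays faster than any power of $k$, uniformly in $T$. This proves the first claim.
\end{proof}

\begin{lemma}\label{lem:fkg}
For all $t,\ell>0$ we have $\mathrm{Cov}\big(\la u(t)^m,\rho_\ell\ra,\la u(t),\rho_\ell\ra\big)\geq0$.
\end{lemma}

\begin{proof}
Let $X$ be either of the two variables. It is a square integrable function of $Z$, so $X=\EE X+\int_0^t\la H,\mathrm{d}Z\ra$ with $H$ predictable. By It\^o's isometry it suffices to show that $H\geq0$.

Let $h\geq0$ be bounded, predictable and compactly supported in $[0,t]\times\RR^d$, and let $\eps>0$. Let $\PP_\eps$ be the Girsanov measure under which $\tilde Z=Z-\eps\int_0^\cdot h$ is a Wiener process. Under $\PP_\eps$, the process $u$ solves the equation driven by $\tilde Z$ with the additional drift $\eps\sigma(u)\,\kappa*h\geq0$. By \eqref{eq:comparison} it dominates the tame solution driven by $\tilde Z$ without this drift. Hence $\EE_\eps X\geq\EE X$. Differentiating at $\eps=0$ gives $\EE\int_0^t\la H,h\ra\geq0$, and $h$ was arbitrary.
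\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}

Fix $T\geq16$ and $\lambda>0$. Set $\ell=T^{1/(2(d-1))}$ and $\beta=\frac{d-2}{2(d-1)}$, so that $\ell^{2-d}=\ell/\sqrt T=T^{-\beta}$. A bar denotes convolution with $\rho_\ell$.

Let $(z,f,g)$ be a homogeneous triple on $[0,T]$ with zero defect, $\sup_t\EE z^2<\infty$ and $\fint_0^T\EE(f^2+g^2)\leq C$. Define
\[
 \cE(t)=\EE\big[\bar z(t)\,(G_\lambda*\bar z(t))\big]\geq0 .
\]
We have $\Delta G_\lambda=\lambda G_\lambda-\delta_0$ and $\|G*\rho_\ell\|_{L^\infty}\leq C\ell^{2-d}$. It\^o's formula and homogeneity therefore give
\[
 \cE'\leq-2\,\EE[\bar f\bar z]+2\,\EE[\bar f\,(\lambda G_\lambda*\bar z)]+C\ell^{2-d}\,\EE g^2 .
\]
The Fourier multiplier of $\lambda G_\lambda$ lies in $[0,1]$, so $\EE(\lambda G_\lambda*\bar z)^2\leq\lambda\cE$. Hence the middle term is at most $\cE/T+\lambda T\,\EE f^2$. For $t\leq T$ we conclude that
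\begin{equation}\label{eq:energy}
 e^{-t/T}\cE(t)+2\int_0^te^{-s/T}\,\EE[\bar f\bar z]\dd s\leq\cE(0)+CT(\lambda T+T^{-\beta}).
\end{equation}
Smoothing has made the It\^o correction small, but $\bar f\bar z$ has no sign. Lemma \ref{lem:interaction} repairs this.

\begin{proposition}\label{prop:contraction}
Let $v_1,v_2$ be jointly homogeneous tame solutions satisfying \eqref{eq:moments}, and let $\cE$ correspond to $z=v_1-v_2$. Then
\[
 \big(\EE|v_1(T)-v_2(T)|\big)^{m+1}\leq C\big(\cE(0)/T+\lambda T+T^{-\beta}\big).
\]
\end{proposition}

\begin{proof}
Let $(y^\pm,f^\pm,g^\pm)$ be the triples of $z^\pm$. Their difference $(z,f,g)$ has zero defect, so they have the same defect $\nu\geq0$. Take expectations in \eqref{eq:defect} and use homogeneity. This shows that $\EE|z(t)|$ is non-increasing and that
\[
 \EE\nu([0,T]\times B_{10\ell})\leq|B_{10\ell}|\,\EE v_2(0)\leq C\ell^d ,
\]
where we used that $\EE v_2(t)$ is constant. By Lemma \ref{lem:interaction}, $\fint_0^T\EE[\overline{f^+}\,\overline{y^-}+\overline{f^-}\,\overline{y^+}]\leq CT^{-\beta}$. Next,
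\[
 \bar f\bar z=\overline{|f|}\;\overline{|z|}-2\big(\overline{f^+}\,\overline{y^-}+\overline{f^-}\,\overline{y^+}\big).
\]
Since $|f|\geq|z|^m$, Jensen's inequality gives $\EE[\overline{|f|}\,\overline{|z|}]\geq(\EE|z(T)|)^{m+1}$ at all times in $[0,T]$. Insert these facts in \eqref{eq:energy} with $t=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Let $\lambda=T^{-2}$ and $0\leq T'\leq T$. Set $v_1=u_{-T'}(\cdot;\theta)$ and $v_2=u_0(\cdot;\theta)$. They satisfy \eqref{eq:moments} by Lemma \ref{lem:moments}. Apply \eqref{eq:energy} on $[-T',T-T']$ to the triple $(v_1-\theta,v_1^m-\theta^m,\sigma(v_1))$. Its initial energy is zero, and $\EE[\bar f\bar z]\geq0$ by Lemma \ref{lem:fkg}. So the energy of $v_1(0)-\theta=v_1(0)-v_2(0)$ is at most $CT^{1-\beta}$. Proposition \ref{prop:contraction} now gives $\EE|v_1(T)-v_2(T)|\leq CT^{-\alpha}$. Shifting time and summing over dyadic multiples of $t-s$, we obtain
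\[
 \EE|u_s(t;\theta)-u_{s'}(t;\theta)|\leq C_\theta(t-s)^{-\alpha},\qquad s'\leq s\leq t-16 .
\]
For $t-s<16$ the left side is at most $2\theta$. Hence $v_\theta(t)=\lim_{s\to-\infty}u_s(t;\theta)$ exists, with the stated rate.

The limit inherits the mean, the monotonicity in $\theta$ and the commutation with translations. By Fatou's lemma it also inherits both bounds of Lemma \ref{lem:moments}. In particular,
\[
 \EE|v_\theta-\theta|=2\,\EE(v_\theta-\theta)^+\leq C\theta^{(3-m)/2}=o(\theta)\qquad\text{as }\theta\to\infty .
\]
Finally, for each bounded interval $I$, Lemma \ref{lem:moments} provides times $s_j\to-\infty$ along which $\int_I\EE u_{s_j}(t;\theta)^{2m+2}\dd t$ is bounded. By Lemma \ref{lem:closure}, $v_\theta$ has a version which is a solution.
\end{proof}

\section{Proofs of ergodicity}\label{s:ergodicity}

\subsection{A local maximum principle}

Fix an exponent $q$ with $\max\{m,1+\frac2d\}<q<m+\frac2d$. We first show that a mass of order $R^d$ spreads out and survives for a time of order $R^2$, however concentrated it is initially.

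\begin{lemma}\label{lem:spread}
For every $\Lambda>0$ there are $t_0\in(0,\frac1{16})$ and $R_0$ with the following property. Let $R\geq R_0$, and let $\xi\geq0$ be bounded, $\cF_0$-measurable and supported in $B_R$, with $\int\xi=M:=\Lambda R^d$. Then, with probability at least $\frac12$, the solution $w=u_0(\cdot;\xi)$ satisfies
\[
 \inf_{t\leq t_0R^2}\int_{B_{2R}}w(t)\geq\frac M2,\qquad\int_0^{t_0R^2}\!\!\int_{\RR^d}w^q\leq R^{d+2}.
\]
\end{lemma}

\begin{proof}
Constants may depend on $\Lambda$, but not on $\sup\xi$. By Proposition \ref{prop:wp}, the total mass $\int w$ is a continuous martingale. Let $\tau$ be the first time it reaches $2M$. Set
\[
 e(s)=R^{-d-2}\|w(sR^2)\|_{\dot H^{-1}}^2\one_{\{sR^2<\tau\}},\qquad n(s)=R^{-d}\one_{\{sR^2<\tau\}}\int w(sR^2)^{m+1}.
\]
We have $C_0\sigma(a)^2\leq a^{m+1}+Ca$. So It\^o's formula in $\dot H^{-1}$ and \eqref{eq:HS} give, for $s\leq s'$,
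\begin{equation}\label{eq:ode}
 \EE e(s')+\int_s^{s'}\EE n\leq\EE e(s)+C(s'-s).
\end{equation}
Sobolev's inequality gives $\|w\|_{\dot H^{-1}}\leq C\|w\|_{L^{2d/(d+2)}}$. Interpolating between $L^1$ and $L^{m+1}$, we get $n\geq c\,e^{1+\gamma}$ with $1+\gamma=\frac{dm}{d-2}$. Hence $\omega(s)=\EE e(s)-Cs$ is non-increasing and satisfies $\omega'\leq-c(\omega^+)^{1+\gamma}$ almost everywhere. It follows that $\EE e(s)\leq Cs^{-1/\gamma}$ for $s\leq1$, and then $\int_s^{2s}\EE n\leq Cs^{-1/\gamma}$ by \eqref{eq:ode}.

Let $p\in\{m,q\}$. Before $\tau$, interpolation gives $R^{-d}\int w^p\leq Cn^{(p-1)/m}$. By Jensen's inequality,
\[
 \int_s^{2s}\EE n^{(p-1)/m}\leq Cs^{1-\frac{d(p-1)}{d(m-1)+2}}.
\]
The exponent is positive because $p<m+\frac2d$. Summing over dyadic $s$, we find $\delta>0$ such that for all $t_0\leq1$
\begin{equation}\label{eq:Lq}
 \EE\int_0^{t_0R^2\wedge\tau}\!\!\int(w^m+w^q)\leq Ct_0^\delta R^{d+2}.
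\end{equation}

If $0\leq\phi\leq1$, the quadratic variation of $\la w,\phi\ra$ grows at rate at most $\int(\kappa*\sigma(w))^2$. Before $\tau$ this is at most $CM+C\int(\kappa*w)^2$, and $\kappa*w\leq CM$. Treating $q\leq2$ and $q>2$ separately, the rate is at most $CM+C(1+M^{2-q})\int w^q$. By \eqref{eq:Lq}, the expected quadratic variation at time $t_0R^2\wedge\tau$ is at most
\[
 CR^{d+2}\big(1+R^{d(2-q)}\big)=o(M^2)\qquad\text{as }R\to\infty,
\]
since $d\geq3$ and $q>1+\frac2d$. With $\phi=1$, Doob's inequality gives $\PP(\tau\leq t_0R^2)\to0$. With $\phi=\zeta_{2R}$, the process $\la w,\phi\ra$ starts at $M$ and its martingale part is $o(M)$ in probability. By \eqref{eq:Lq}, its drift up to time $t_0R^2\wedge\tau$ has expected total variation at most $Ct_0^\delta R^d$. Choose $t_0$ small and then $R_0$ large.
\end{proof}

Next we show that a bound on the mass gives integrability beyond the power $m$.

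\begin{lemma}\label{lem:local}
Let $R,L\geq1$, let $u$ be a solution on $[0,LR^2]$, and let $\tau\leq LR^2$ be a stopping time such that $\int_{B_{2R}}u(t)\leq\Lambda R^d$ for $t<\tau$. Then
\[
 \EE\int_{R^2\wedge\tau}^\tau\int_{B_R}u^{m+1}\leq C_{L,\Lambda}R^{d+2}.
\]
\end{lemma}

\begin{proof}
For $a\in[1,2]$ let $Q_a=[(2-a)R^2,\infty)\times B_{aR}$ and $I(a)=R^{-d-2}\,\EE\int_{Q_a}\one_{\{t<\tau\}}u^{m+1}$. By a further stopping, removed at the end by monotone convergence, we may assume that $I(2)<\infty$.

Given $1\leq a<b\leq2$, let $\psi(t,x)$ be a standard cutoff function, equal to $1$ on $Q_a$ and supported in $Q_b$. Set $U=G*(\psi u)$. The process $\psi u$ is an $\dot H^{-1}$-valued semimartingale starting from $0$, and $\Delta(\psi U)=-\psi^2u+2\nabla\psi\cdot\nabla U+U\Delta\psi$. It\^o's formula for its squared norm and \eqref{eq:HS} give
\begin{equation}\label{eq:localenergy}
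 2\,\EE\int_0^\tau\!\!\int\psi^2u^{m+1}\leq\EE\int_0^\tau\!\!\int\Big(2uU|\partial_t\psi|+u^m\big(4|\nabla\psi||\nabla U|+2U|\Delta\psi|\big)+C_0\psi^2\sigma(u)^2\Big).
\end{equation}
Write $|h|_p=(\fint_{B_{2R}}|h|^p)^{1/p}$ and $N=|u\one_{Q_b}|_{m+1}$. Choose $p\in(1,m+1)$ with $\frac1p-\frac1{m+1}<\frac1d$. Young's convolution inequality and interpolation with the mass bound give, for some $\vartheta\in(0,1)$,
\[
 R^{-2}|U|_{m+1}+R^{-1}|\nabla U|_{m+1}\leq C|\psi u|_p\leq CN^{1-\vartheta}.
\]
So the spatial integral on the right of \eqref{eq:localenergy} is at most
\[
 CR^d(b-a)^{-2}\big(1+N^2+N^{m+1-\vartheta}\big).
\]
Both powers of $N$ are smaller than $m+1$. By Young's inequality, $I(a)\leq\frac12I(b)+C(b-a)^{-k}$ for some $k>0$. Iterating along $a_j=2-\eta^j$, with $\eta<1$ and $\eta^{-k}<2$, gives $I(1)\leq C$.
\end{proof}

The two lemmata let us pass from closeness in measure on a large ball to closeness on a fixed ball.

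\begin{proposition}\label{prop:max}
For all $\theta\geq0$, $r\geq1$ and $\eps>0$ there are $L,R_0,C_\eps$ such that, for all $R\geq R_0$, every solution $u$ on $[0,LR^2]$ and both signs,
\begin{equation}\label{eq:max}
 \EE\fint_0^{LR^2}\!\!\fint_{B_r}(u-v_\theta)^\pm\wedge1\leq\eps+C_\eps\,\EE\fint_0^{LR^2}\!\!\fint_{B_{8R}}(u-v_\theta)^\pm\wedge1 .
\end{equation}
\end{proposition}

\begin{proof}
Write $v=v_\theta$, fix $L\geq25$ and a sign, and let $(y,f,g)$ be the triple of $(u-v)^\pm$. Consider a sequence of radii $R\to\infty$ and of solutions along which the expectation on the right of \eqref{eq:max} tends to $0$. We show that the upper limit of the left side is at most $\omega(L)$, where $\omega$ depends only on $d,m$ and $\omega(L)\to0$ as $L\to\infty$.

This suffices. Indeed, choose $L$ with $\omega(L)<\eps$. Then there are $\delta,R_0$ such that the left side is at most $\eps$ whenever $R\geq R_0$ and the expectation on the right is at most $\delta$. The left side never exceeds $1$, so we can take $C_\eps=1/\delta$.

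Put $T=LR^2$ and $T'=T-R^2$.

\emph{Step 1: Uniform integrability.} We find stopping times $\tau\leq T'$ such that, along the sequence,
\begin{equation}\label{eq:ui}
 \PP(\tau<T')\to0,\qquad R^{-d-2}\,\EE\int_{R^2\wedge\tau}^\tau\int_{B_R}f^{(m+1)/m}\ \text{ is bounded}.
\end{equation}
For the sign $-$ we have $f\leq v^m$, and we take $\tau=T'$. For the sign $+$ let $\Lambda=2|B_2|(2\theta+3)$, $M=\Lambda(4R)^d$ and
\[
 \tau=T'\wedge\inf\{t\geq0:\la u(t),\zeta_{4R}\ra\geq2M\}.
\]
Since $f\leq u^m$, the second part of \eqref{eq:ui} follows from Lemma \ref{lem:local}.

To prove the first part, choose $n$ so large that the event $A=\{\tau<T',\ \la u(\tau)\wedge n,\zeta_{4R}\ra\geq M\}$ has probability at least $\frac12\PP(\tau<T')$. On $A$, let $\xi\leq u(\tau)$ be the multiple of $\zeta_{4R}\,(u(\tau)\wedge n)$ that has mass $M$. Let $w$ be the tame solution started from $\xi$ at time $\tau$, under $\PP(\cdot\mid A)$. By \eqref{eq:comparison}, $w\leq u$. Apply Lemma \ref{lem:spread} with radius $4R$, and set $Q=[\tau,\tau+16t_0R^2]\times B_{8R}$. With probability at least $\frac12\PP(A)$,
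\[
 \fint_Qw\geq2\theta+3,\qquad\fint_Qw^q\leq C_\Lambda .
\]
Fix $N\geq1$ with $N^{1-q}C_\Lambda\leq1$. Distinguishing the cases $w>N$ and $w\leq N$, we see that
\[
 w\leq v+N(y\wedge1)+N^{1-q}w^q .
\]
So on this event either $\fint_Q y\wedge1\geq1/N$ or $\fint_Qv\geq2\theta+1$. The first alternative has vanishing probability by the hypothesis and Markov's inequality. For the second, note that $Q$ is covered by two out of a fixed finite number of deterministic cylinders of the same size. The average of $v$ over each of them tends to $\theta$ in probability, by the ergodic theorem. So the second alternative also has vanishing probability. Thus $\PP(A)\to0$, which proves \eqref{eq:ui}.

\emph{Step 2: From $B_R$ to $B_r$.} Let $\chi:\RR\to[0,1]$ be supported in $[R^2,T']$ and equal to $1$ on $[2\sqrt LR^2,T-2\sqrt LR^2]$. Taking a high power of a smooth cutoff function, we can arrange that $|\chi'|\leq CL^{-1/2}R^{-2}\chi^{1/m}$. For $a\in[r,R]$ set
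\[
 I(a)=\frac1T\,\EE\int_0^\tau\chi\fint_{B_a}f\dd t,\qquad I^*=\sup_{r\leq a\leq R}I(a).
\]
By \eqref{eq:ui}, $I^*<\infty$ for each $R$. By hypothesis, $y\to0$ in normalised measure on $\Omega\times[0,T]\times B_R$. The law of $v$ is fixed, so $f\to0$ in the same sense. Hence $I(R)\to0$ by \eqref{eq:ui}.

Test \eqref{eq:defect} with $\chi\phi_{a,R}$ up to time $\tau$. The stochastic integral has mean zero, since $g$ is square integrable on the relevant set (by Lemma \ref{lem:local} for the sign $+$). Dropping the defect and the terminal value, we get
\[
 I(a)\leq I(R)+\frac1T\,\EE\int_0^\tau|\chi'|\,\la y,\phi_{a,R}\ra\dd t .
\]
Let $a_j$ run through the distinct values of $2^ja\wedge R$, $j\geq0$. By \eqref{eq:newton}, $\la y,\phi_{a,R}\ra\leq C\sum_ja_j^2\fint_{B_{a_j}}y$, and $\sum_ja_j^2\leq CR^2$. Since $y^m\leq f$, Jensen's inequality gives
\[
 I^*\leq I(R)+CL^{-1/2}(I^*)^{1/m},\qquad\text{so}\qquad I^*\leq2I(R)+CL^{-\frac m{2(m-1)}}.
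\]
The left side of \eqref{eq:max} is at most $I(r)^{1/m}+4L^{-1/2}+\PP(\tau<T')$. This proves the claim with $\omega(L)=C(L^{-1/2}+L^{-1/(2(m-1))})$.
\end{proof}

\subsection{Asymptotic comparability}

We now show that, most of the time, any solution lies almost entirely on one side of $v_\theta$.

\begin{proposition}\label{prop:order}
Fix $\theta\geq0$ and $r,h\geq1$, and let $D_\theta^\pm(t)=\fint_t^{t+h}\fint_{B_r}(u-v_\theta)^\pm\wedge1$. Then, uniformly over all solutions $u$ on $[0,\infty)$,
\[
 \lim_{T\to\infty}\fint_0^T\EE\min\{D_\theta^+(t),D_\theta^-(t)\}\dd t=0 .
\]
\end{proposition}

\begin{proof}
Fix $\eps>0$ and take $L,R_0,C_\eps$ from Proposition \ref{prop:max}. Write $v=v_\theta$. By Theorem \ref{thm:family} there is $\theta'>\theta$ such that $v'=v_{\theta'}$ satisfies $C_\eps\PP(v'<v+1)\leq\eps$. Below, $o(1)$ refers to $T\to\infty$ and is uniform in $u$.

\emph{Step 1: Truncation.} Let $\nu$ and $\nu'$ be the defects of the triples of $y^-=(v-u)^+$ and $(v'-u)^+$. Set
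\[
 y^+=(u\wedge v'-v)^+=(v'-v)-(v'-u)^++(v-u)^+ .
\]
The same identity holds for $f^+=((u\wedge v')^m-v^m)^+$ and $g^+=(\sigma(u\wedge v')-\sigma(v))^+$. So $(y^+,f^+,g^+)$ has defect $\nu-\nu'$. The triples of $y^+$ and $y^-$ satisfy the hypotheses of Lemmata \ref{lem:prop} and \ref{lem:interaction} with $V=v'$, whatever $u$ is. Moreover,
\begin{equation}\label{eq:trunc}
 (u-v)^\pm\wedge1\leq y^\pm+\one_{\{v'<v+1\}} .
\end{equation}

\emph{Step 2: A scale with little dissipation.} Test the equations of $(v-u)^+$ and $(v'-u)^+$ with $\phi=\phi_{1,\sqrt T}$. Since $\int\phi\leq CT$ and $\int(\Delta\phi)^+\leq1$, we get
\[
 \EE\int_{[0,T]\times\RR^d}\phi\dd(\nu+\nu')\leq CT\,\big(\theta'+\EE(v')^m\big).
\]
Let $\mathfrak d(\ell)=T^{-1}\ell^{2-d}\,\EE(\nu+\nu')([0,T]\times B_{10\ell})$. For large $T$, the lower bound in \eqref{eq:newton} shows that the sum of $\mathfrak d(\ell)$ over dyadic $\ell\in[T^{1/8},T^{1/4}]$ is at most $C$. We fix one such $\ell$ with $\mathfrak d(\ell)\leq C/\log T$.

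Let $Y^\pm(t)=\fint_{B_\ell}y^\pm(t)$ and $Y=\min\{Y^+,Y^-\}$. Since $f^+\geq(y^+)^m$, Lemma \ref{lem:interaction} gives
\[
 \fint_0^T\EE Y^{m+1}\dd t\leq C\big(\ell^2/T+\mathfrak d(\ell)\big)^{1/2}=o(1).
\]

\emph{Step 3: Persistence of the sign.} Let $A_t^+=\{Y^+(t)\leq Y^-(t)\}\in\cF_t$ and let $A_t^-$ be its complement. Let $R=\eta\ell$ with $\eta\leq\frac1{16}$. For $0\leq s\leq LR^2$, Lemma \ref{lem:prop} with radius $\ell$ and $p=d$ gives
\[
 \EE\one_{A_t^\pm}\fint_{B_{8R}}y^\pm(t+s)\leq C\eta^{-d}\Big(\EE Y(t)+\ell^{-d}\,\EE\nu'([t,t+LR^2]\times B_\ell)\Big)+CL^d\eta^d .
\]
Fix $\eta$, independently of $T$, so small that $C_\eps CL^d\eta^d\leq\eps$. Average over $t\in[0,T-LR^2]$. The average of $\EE Y(t)$ is $o(1)$ by Step 2. The average of the term with $\nu'$ is at most $2L\eta^2\mathfrak d(\ell)=o(1)$.

\emph{Step 4: Conclusion.} The processes $u\one_{A_t^\pm}+v\one_{A_t^\mp}$ are solutions on $[t,\infty)$, and $R\geq R_0$ for large $T$. Apply Proposition \ref{prop:max} to them from time $t$, with the corresponding sign, and add the two bounds. By \eqref{eq:trunc} and Step 3,
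\[
 \fint_0^{T-LR^2}\EE\min_\pm\fint_t^{t+LR^2}\!\!\fint_{B_r}(u-v)^\pm\wedge1\,\dd t\leq6\eps+o(1).
\]
The minimum is at least $\fint_t^{t+LR^2}\min_\pm D_\theta^\pm(s)\dd s-h/(LR^2)$. Since $R\to\infty$ and $R^2/T\to0$, the claim follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:liouville} and Corollary \ref{cor:density}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a rational $\eps>0$. Let $\theta_j=j\eps$ for $0\leq j\leq n$, with $n$ so large that $\EE e^{-v_{\theta_n}}\leq\eps$. Put $\theta_{n+1}=\infty$ and $v_\infty=\infty$. Each of the variables
\[
 X_j(t)=\fint_t^{t+h}\!\!\fint_{B_r}\big(e^{-v_{\theta_j}}-e^{-v_{\theta_{j+1}}}\big),\qquad0\leq j\leq n,
\]
has mean at most $\eps$. By the ergodic theorem we can choose $h\geq r/\eps$ with $\EE\max_jX_j(t)\leq2\eps$.

Given $(\omega,t)$, let $i\leq n$ be the largest index with $D^-_{\theta_i}(t)\leq D^+_{\theta_i}(t)$. It exists because $D_0^-=0$. Pointwise,
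\[
 |e^{-u}-e^{-v_{\theta_i}}|\leq(u-v_{\theta_i})^-\wedge1+(u-v_{\theta_{i+1}})^+\wedge1+e^{-v_{\theta_i}}-e^{-v_{\theta_{i+1}}} .
\]
By the choice of $i$,
\[
 \inf_{\theta\in\QQ_+}\fint_t^{t+h}\!\!\fint_{B_r}|e^{-u}-e^{-v_\theta}|\leq\sum_{j=0}^n\min_\pm D^\pm_{\theta_j}(t)+\max_jX_j(t).
\]
By Proposition \ref{prop:order}, the expected time average of the right side is at most $2\eps+o(1)$, uniformly in $u$. Now average the corresponding infimum for the windows $[s,s+r]$ over $s\in[t,t+h]$. The result exceeds the left side by at most $r/h\leq\eps$. Since $\eps$ was arbitrary, \eqref{eq:main} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
The pair $(u,v_\theta)$ is stationary, so $\EE\min_\pm D^\pm_\theta(t)$ does not depend on $t\in\RR$. By Proposition \ref{prop:order} it vanishes for all $r$ and $h$. Thus almost surely, for every $\theta\in\QQ_+$, one of the inequalities $u\leq v_\theta$ and $u\geq v_\theta$ holds almost everywhere in $\RR\times\RR^d$.

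Let $\Theta=\sup\{\theta\in\QQ_+:u\geq v_\theta\}$. It is finite because $v_\theta\uparrow\infty$ almost everywhere. With $\theta$ ranging over $\QQ_+$ and $\sup\emptyset=0$,
\begin{equation}\label{eq:sandwich}
 \sup_{\theta<\Theta}v_\theta\leq u\leq\inf_{\theta>\Theta}v_\theta .
\end{equation}
The variable $\Theta$ is invariant under time shifts. So its conditional law given $Z$ is a shift invariant function of $Z$, and is therefore deterministic. This means that $\Theta$ is independent of $Z$. If $\Theta$ is replaced by a constant, the two outer fields in \eqref{eq:sandwich} are ordered and have the same mean, so they coincide. By independence and Fubini's theorem they also coincide for the random $\Theta$. Hence $u=v_\Theta$, and by stationarity the law of $u(0)$ is a mixture of the $\mu_\theta$.

Conversely, take any $\Theta$ independent of $Z$ and add it to every $\cF_t$. Then $v_\Theta$ is a stationary solution, so every mixture is invariant.
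\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
We have $u_0(\cdot;\xi)\leq u_0(\cdot;\|\xi\|_{L^\infty})$, so Lemma \ref{lem:moments} gives uniform integrability in time average. By Proposition \ref{prop:max} it is then enough to show that, for each $s>0$ and with $T=sR^2$,
\[
 \EE\fint_{B_{8R}}|u_0(T;\xi)-v_\theta(T)|\to0\qquad\text{as }R\to\infty .
\]
Fix $N\geq16$ and let $\xi'$ be the periodic extension of $\xi$ from the cube $[-NR,NR]^d$. By Lemma \ref{lem:prop} with $p=d$, replacing $\xi$ by $\xi'$ changes this expectation by at most $Cs^dN^{-d}$.

Shift $\xi'$ by an independent vector, uniformly distributed in the cube. The resulting solution is jointly homogeneous with $v_\theta$. Apply Proposition \ref{prop:contraction} to this pair with $\lambda=\eps/T$. We claim that $\lambda\cE(0)\to0$ as $R\to\infty$. The contribution of $v_\theta(0)-\theta$ vanishes by ergodicity. The contribution of $\xi'-\theta$ is bounded by a constant times the squared $H^{-1}$-norm of $\xi(R\,\cdot)-\theta$ on a fixed torus, which vanishes by Rellich's theorem. Since $\eps$ is arbitrary, the average of $\EE|u_0(T;\xi')-v_\theta(T)|$ over the cube tends to $0$. So does its average over $B_{8R}$. Finally let $N\to\infty$.
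\end{proof}

\appendix

\section{Kato's inequality}\label{ap:kato}

\begin{proof}[Proof of Lemma \ref{lem:kato}]
\emph{Step 1: A chain rule.} Write $u_1=u$ and $u_2=v$. Let $H\in C^2([0,\infty)^2)$ have bounded first and second derivatives. Assume that for some $\delta>0$ the partial derivative $H_i$ vanishes when the $i$-th argument is at most $\delta$. We claim that, with $H$ evaluated at $(u_1,u_2)$,
\begin{equation}\label{eq:chain}
\begin{split}
 \mathrm{d}\la H,\phi\ra={}&\sum_i\Big(-\la\nabla u_i^m,\nabla(H_i\phi)\ra\dd t+\la H_i\sigma(u_i)\phi,\mathrm{d}W\ra\Big)\\
 &+\frac{\Gamma(0)}2\sum_{i,j}\la H_{ij}\sigma(u_i)\sigma(u_j),\phi\ra\dd t .
\end{split}
\end{equation}
Apply It\^o's formula to $H(u_\eps,v_\eps)$, where $u_\eps=\rho_\eps*u$ and $v_\eps=\rho_\eps*v$, and let $\eps\to0$. Only the gradient term needs an argument. Suppose that $u_\eps(x)\geq\delta$, and let $a^m=\fint_{B_\eps(x)}u^m$. Then $a\geq c\delta$ and $|u-a|\leq a^{1-m}|u^m-a^m|$. By Poincar\'e's inequality,
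\[
 |\nabla u_\eps(x)|\leq\frac C\eps\fint_{B_\eps(x)}|u-a|\leq C_\delta\fint_{B_\eps(x)}|\nabla u^m| .
\]
The same holds for $v$. So $H_i(u_\eps,v_\eps)$ is almost surely bounded in $L^2_{\rm loc}H^1_{\rm loc}$, and it converges weakly there to $H_i(u,v)$. Since $\nabla(u_i^m)_\eps$ converges strongly, \eqref{eq:chain} follows.

\emph{Step 2: No defect at zero.} Let $A(a)=a^m$, and write $\nabla u=\nabla u^m/A'(u)$ on $\{u>0\}$. Let $\sT$ be smooth and convex, with $\sT=0$ on $[0,\delta]$, $\sT'=1$ on $[2\delta,\infty)$ and $\sT''\leq C/\delta$. Fix $\phi\geq0$. We claim that, in probability on bounded time intervals,
\begin{equation}\label{eq:zero}
 \iint\phi\,\sT''(u)\big(\sigma(u)^2+\nabla u\cdot\nabla u^m\big)\to0\qquad\text{as }\delta\to0,
\end{equation}
and likewise for $v$. The first summand vanishes because $\sT''(u)\sigma(u)^2\leq C\one_{\{\delta<u<2\delta\}}$. For the second, subtract \eqref{eq:chain} with $H=\sT(u)$ from the equation for $u$. All other terms in the difference vanish in the limit. Indeed, $|u-\sT(u)|\leq2\delta$ and $1-\sT'(u)\to\one_{\{u=0\}}$, while $\sigma(u)$ and $\nabla u^m$ vanish almost everywhere on $\{u=0\}$.

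\emph{Step 3: The positive part.} Let $U=\sT(u)$ and $V=\sT(v)$. Let $\eta$ be smooth and convex, with $\eta=0$ on $(-\infty,\eps]$, $\eta'=1$ on $[2\eps,\infty)$ and $\eta''\leq C/\eps$. Apply \eqref{eq:chain} with $H=\eta(U-V)$. Since $|H-(u-v)^+|\leq C(\delta+\eps)$, the process $\la(u-v)^+,\phi\ra$ is continuous. The integrands containing $\eta''$ are $\phi$ times
\[
 I_1=-\eta''\,\nabla(U-V)\cdot\big(A'(u)\nabla U-A'(v)\nabla V\big),\qquad I_2=\tfrac{\Gamma(0)}2\eta''\big(\sT'(u)\sigma(u)-\sT'(v)\sigma(v)\big)^2 .
\]
They are supported in $E_\eps=\{\eps\leq U-V\leq2\eps\}$. On this set $u>v$, and $0\leq\sT''\leq C/\delta$ implies
\[
 U-V\geq\sT'(v)(u-v)+c\,\delta\,|\sT'(u)-\sT'(v)|^2 .
\]
We use this, the inequality $(\sqrt a-\sqrt b)^2\leq|a-b|$, the Lipschitz continuity of $1/A'$ on $[\delta,\infty)$, and Assumption \ref{as}. They give
\begin{align*}
 I_1&\leq\eta''\,|A'(u)-A'(v)|\,|\nabla U||\nabla V|\leq C_\delta\one_{E_\eps}|\nabla u^m||\nabla v^m|,\\
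 I_2&\leq C_\delta\one_{E_\eps}\big(1+\sigma(u)^2\big).
\end{align*}
Both bounds tend to $0$ in $L^1_{\rm loc}$ as $\eps\to0$. The terms containing $\eta'\sT''$ are bounded by a constant times the integrals in \eqref{eq:zero}. With $\tilde A=\int_0^\cdot\sT'A'$, the remaining terms converge as $\eps\to0$ to
\[
 \la(\tilde A(u)-\tilde A(v))^+,\Delta\phi\ra\dd t+\big\la\one_{\{U>V\}}\big(\sT'(u)\sigma(u)-\sT'(v)\sigma(v)\big)\phi,\mathrm{d}W\big\ra .
\]
Now let $\delta\to0$ and use that $\sigma$ is non-decreasing. We find that the continuous process
\[
 \int\la f,\Delta\phi\ra\dd t+\int\la g\phi,\mathrm{d}W\ra-\la y,\phi\ra
\]
is non-decreasing for each $\phi\geq0$. It is linear in $\phi$, so the Riesz representation theorem provides $\nu$.

A drift $b$ adds the term $(1-\sT'(v))b\to0$ in Step 2 and the term $-\eta'\sT'(v)b\leq0$ in Step 3. The conclusion is unchanged.
\end{proof}

\begin{lemma}\label{lem:closure}
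Let $u_j$ be solutions on a bounded open interval $I$. Assume that, for every $R$, they are bounded in $L^{2m+2}(\Omega\times I\times B_R)$ and converge to $u$ in $L^1(\Omega\times I\times B_R)$. Then $u$ has a version which is a solution on $I$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:chain} to $H(u_j)$ with a cutoff function in space and time. Here $H(0)=H'(0)=0$, and $H''\in C_c((0,\infty))$ increases to $ma^{m-1}$. Integrate by parts in the term containing the gradient of the cutoff, and use the Burkholder--Davis--Gundy inequality. For compact $J\subset I$ this bounds
\[
 \EE\sup_{t\in J}\int_{B_R}u_j(t)^{m+1}+\EE\int_J\int_{B_R}|\nabla u_j^m|^2
\]
uniformly in $j$. Moreover, $u_j^m\to u^m$ and $\sigma(u_j)\to\sigma(u)$ in $L^2(\Omega\times I\times B_R)$. So the terms of the weak formulation converge in probability, uniformly in time. The bounds show that the limit takes values in $L^{m+1}_{\rm loc}$ at all times and that $u^m\in L^2_{\rm loc}H^1_{\rm loc}$.
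\end{proof}

\section{Existence}\label{ap:existence}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
Uniqueness and comparison follow from \eqref{eq:comparison}, whose proof does not use this proposition. For existence we follow the compactness scheme of \cite[Appendix A]{DGT}. Let $s=0$ and $\xi\leq k$.

Choose smooth odd functions $A_n$ with bounded derivatives and $A_n'\geq1/n$ such that, for $a\geq0$,
\[
 c\,(a\wedge1)^{m-1}\leq A_n'(a)\leq C(1+a^{m-1}),\qquad A_n(a)\to a^m\ \text{ locally uniformly}.
\]
Choose Lipschitz functions $\sigma_n\to\sigma$ which vanish on $(-\infty,0]$ and satisfy Assumption \ref{as} uniformly in $n$. Extend $\xi$ and $Z$ periodically from $[-n,n)^d$. The resulting non-degenerate equation on the torus has a unique solution $u_n\in C_tL^2_x\cap L^2_tH^1_x$, and this solution is monotone in its initial condition (see \cite{DHV} and \cite[Section 5]{DGG}). So $u_n$ lies between $0$ and the solution started from $k$, whose law is translation invariant.

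The expected mass of $u_n$ is constant. For $p\geq2$, It\^o's formula gives
\[
 \frac{\mathrm{d}}{\mathrm{d}t}\EE\int u_n^p\leq C_p\,\EE\int(u_n+u_n^p).
\]
Applied to the solution started from $k$, this yields local moment bounds that are uniform in $n$ and $x$. Applied to $u_n$ itself, it yields the global bounds when $\xi$ has compact support. Next apply It\^o's formula to $\int\psi^2\int_0^{u_n}A_n$, with $\psi$ a cutoff function in the local case and $\psi=1$ in the global case. This gives the corresponding bounds on $\nabla A_n(u_n)$ in $L^2_{t,x}$ and on $\sup_t\int\psi^2u_n^2$.

We have $|A_n(a)-A_n(b)|\geq c\min\{|a-b|^m,|a-b|\}$, so these bounds control the spatial translates of $u_n$. The equation gives H\"older continuity in time with values in $H^{-1}_{\rm loc}$. Hence the laws of $u_n$ are tight in $L^2(0,T;L^2_{\rm loc})\cap C([0,T];H^{-2}_{\rm loc})$.

Pass to the limit in the martingale problem as in \cite[Appendix A]{DGT}. Every limit point of the laws of $(u_n,u_{n'},\xi,Z)$, as $n,n'\to\infty$, describes two tame solutions with the same initial condition and the same noise. They coincide by \eqref{eq:comparison}. By \cite[Lemma 1.1]{GK}, a tight sequence whose joint limit laws are all carried by the diagonal converges in probability. The limit of $u_n$ is the required solution, and it inherits the bounds by Fatou's lemma. It commutes with translations by uniqueness.
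\end{proof}

\end{document}
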